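\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\e}{\epsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dG}{\mathrm d\Gamma}

\begin{document}
\parskip=6pt

\title[Bloch oscillations in a Fermi gas]{Bloch oscillations of an impurity driven through a one-dimensional Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an impurity pulled by a small constant force $F$ through a one-dimensional ideal Fermi gas at zero temperature. It has the same mass as the fermions and interacts with them by a repulsive contact potential of arbitrary strength. We prove that, in the thermodynamic limit and for times of order $F^{-1}|\log F|^{1/2}$, its mean velocity is given by the derivative of its renormalized dispersion law, up to an error $O(F^{1/9})$. This law is periodic, so the impurity performs Bloch oscillations in the absence of a lattice.
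\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that an impurity pulled through a one-dimensional Fermi gas by a weak constant force moves back and forth periodically. The effect originates in the dispersion law, $E(P)$, of the dressed impurity, i.e., the lowest energy of the coupled system at total momentum $P$. In one dimension the gas can take up the momentum $2k_F$ at no cost in energy, so $E$ is periodic. If this law governs the response to a force $F$, the velocity at time $t$ is $E'(P_0+Ft)$, as for an electron in a Bloch band. We show that it does, uniformly in the volume, in McGuire's model \cite{Mc}, where all masses are equal.

Such oscillations were predicted by Gangardt and Kamenev \cite{GK}, see also \cite{SGK1}, and observed in a gas of cold atoms \cite{Me}. The prediction assumes that the system is driven adiabatically. As there is no spectral gap, this assumption has been disputed in the case where the thermodynamic limit precedes the limit $F\to0$; see \cite{GLC1,SGK2,GLC2}. Indeed, according to \cite{LGC}, the state stays close to the ground state only if $F$ vanishes at least as fast as the inverse volume. The adiabatic theorems without a gap \cite{AE,Te} do not decide the question. They require a ground state projection that is differentiable in the parameter, and Anderson's orthogonality catastrophe \cite{An,CZ} destroys this property in large volumes. We know of no earlier proof of the oscillations in a microscopic model in the thermodynamic limit.

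Our result parallels the work of Bach, Chen, Faupin, Fr\"ohlich and Sigal \cite{BCFFS} on an electron coupled to massless photons. They show that the renormalized dispersion law governs the response to a weak force by using regularity in place of a gap. Once the cloud of soft quanta is absorbed into a dressing transformation, the ground states are H\"older continuous in the momentum, and the error is controlled by an infrared scale $\rho$ chosen as a power of the force. Their approximation holds in norm and ends before the momentum has changed by an amount of order one. To reach whole periods, we dress all states of excitation energy below $\rho$, and we let $\rho$ grow with time.

We consider $N$ spinless fermions and one impurity, all of mass one, on a ring of length $L$. We take $N$ odd and choose units in which $k_F=1$, so that
\[
L=\pi N .
\]
On a ring, the force is represented by a vector potential. With $x_0$ the position of the impurity and $p_j=-i\partial_{x_j}$, the Hamiltonian is
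\begin{equation}\label{lab}
\tfrac12(p_0+Ft)^2+\sum_{j=1}^N\big[\tfrac12p_j^2+g\,\delta(x_j-x_0)\big],\qquad g>0 .
\end{equation}
It commutes with $p_0+\dots+p_N$. We fix the value $P_0$ of this operator and measure the positions of the fermions from the impurity. (A static flux makes any $P_0\in\R$ available.) Then \eqref{lab} becomes $H(P_t)$, where $P_t:=P_0+Ft$ and
\begin{equation}\label{fiber}
H(P):=\tfrac12v(P)^2+\sum_{j=1}^N\big[\tfrac12p_j^2+g\,\delta(x_j)\big],\qquad v(P):=P-\sum_{j=1}^Np_j .
\end{equation}
This operator acts on $\bigwedge^NL^2(\R/L\Z)$. It is defined by its quadratic form on the periodic Sobolev space $H^1$, and it has compact resolvent. The operator $v(P)$ is the velocity of the impurity. It is infinitesimally $H(P)$-bounded, so the domain $D$ of $H(P)$ does not depend on $P$, and the equation
\begin{equation}\label{SE}
i\partial_t\psi_t=H(P_t)\psi_t,\qquad\psi_0\in D,
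\end{equation}
has a unique solution in $D$; see \cite[Section X.12]{RS}. We set $E_N(P):=\inf\operatorname{spec}H(P)$.

The dispersion law is known explicitly \cite{Mc,CZ,La}. For $k,\theta\in\R$, let $\pi\delta(k,\theta)$ be the continuous argument of the non-zero number $e^{i\pi\theta}+\frac{2k}g\sin\pi\theta$, with $\delta(k,0)=0$. This phase shift is real analytic, $\delta(k,\theta+1)=\delta(k,\theta)+1$, and
\begin{equation}\label{w}
w(k,\theta):=\partial_\theta\delta(k,\theta)=\big|e^{i\pi\theta}+\tfrac{2k}g\sin\pi\theta\big|^{-2}>0 .
\end{equation}
We define $E:\R\to\R$ by
\begin{equation}\label{E}
E(\cP(\theta)):=\cE(\theta),\quad
\cP(\theta):=\int_{-1}^1\delta(k,\theta)\,dk-1,\quad
\cE(\theta):=\frac12+\int_{-1}^1k\,\delta(k,\theta)\,dk .
\end{equation}
We will see that $E$ has minimal period $2$, and that $E_N(P)-N/6\to E(P)$ as $N\to\infty$.

\begin{theorem}\label{main}
For every $g>0$ there are $\e_0,c,C>0$ with the following property. Let $N$ be odd, $F>0$ and $\e:=F+N^{-1}\le\e_0$. Let $|P_0|\le1$, and let $\psi_0\in D$ be a unit vector with
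\begin{equation}\label{init}
\la\psi_0,H(P_0)\psi_0\ra\le E_N(P_0)+\e .
\end{equation}
Then, for all $0\le t\le c\,F^{-1}|\log\e|^{1/2}$, the solution of \eqref{SE} satisfies
\begin{align}
\big|\la\psi_t,v(P_t)\psi_t\ra-E'(P_t)\big|&\le C\e^{1/9},\label{vel}\\
\la\psi_t,H(P_t)\psi_t\ra-E_N(P_t)&\le C\e^{1/9}.\label{heat}
\end{align}
Moreover, the mean displacement $x(t):=\int_0^t\la\psi_s,v(P_s)\psi_s\ra\,ds$ obeys
\begin{equation}\label{pos}
\big|F\,x(t)-E(P_t)+E(P_0)\big|\le C\e^{1/9}.
\end{equation}
\end{theorem}

\begin{remark}
There is no condition linking $N$ and $F$. In particular, one may let $N\to\infty$ first. The theorem then covers a number of periods, each of duration $2/F$, that diverges as $F\to0$. For $P_0=0$ the impurity travels, to leading order, the distance
\[
\frac{E(1)-E(0)}F=\frac2{\pi F}\int_0^1k\arctan\frac{2k}g\,dk
\]
in half a period, and then returns.
\end{remark}

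\begin{remark}
We do not claim that $\psi_t$ is close to a ground state, so there is no conflict with \cite{LGC}. What \eqref{heat} says is that the excitations created by the force carry almost no energy.
\end{remark}

\begin{remark}
By Girardeau's map \cite{Gi}, the theorem also holds when the host is a gas of impenetrable bosons. Equality of the masses is essential to our proof, which uses the Bethe ansatz for the undriven operators $H(P)$. The discussion in \cite{GLC1,SGK2,GLC2} centers on impurities lighter than the host particles, and we do not settle that case. The exponent $1/9$ is not optimized.
\end{remark}

\subsection{Outline of proof strategy}
Let $K(P)\ge0$ be $H(P)$ minus, essentially, its ground state energy; see \eqref{K}. Its derivative is $G(P):=v(P)-E'(P)$. Positivity of $K$ suggests that $G=O(\rho^{1/2})$ on states with $K\le\rho$. This is not enough, because a solution of $\rho'=\rho^{1/2}$ can leave zero in finite time. Our key estimate, Theorem \ref{key}, is that on such states
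\begin{equation}\label{varpi}
|\la\psi,G\psi\ra|\le C\varpi(\rho)\|\psi\|^2,\qquad\varpi(\rho):=\rho\,|\log\rho|^{1/2},
\end{equation}
uniformly in the volume. Solutions of $\rho'=C\varpi(\rho)$ that start small stay small for a long time.

To prove \eqref{varpi}, we write each eigenvector of $H(P)$ in terms of $N+1$ free fermions with phase shift $\delta(\cdot,\theta)$. This defines a dressing map $\cJ$. The parameter $\theta$ differs from one eigenvector to another, but only by $O(\rho)$ in the range $K\le\rho$. The ground states of the free problem are not continuous in $\theta$ uniformly in the volume. The operators that characterize them are, however, Lipschitz continuous (Section \ref{sec-lip}). We can therefore freeze $\theta$ and reduce \eqref{varpi} to an estimate for free fermions, proven in Appendix \ref{app-free}.

In Section \ref{sec-lim} we show that the state remains below a moving threshold $\rho$. The proof is a propagation estimate in the spirit of \cite{SS}, in which oscillating terms are removed by integration by parts, as in \cite{Ka1}. Theorem \ref{main} follows in Section \ref{sec-proof}.

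All constants depend only on $g$ and on fixed cutoff functions, unless stated otherwise. We use the Helffer--Sj\"ostrand formula \cite[Section 2.2]{Da} in the following form. For $\phi\in C_c^\infty(\R)$ and any prescribed $n$, there is a complex measure $\mu_\phi$ on a bounded subset of $\mathbb C\setminus\R$ such that
\begin{equation}\label{HS}
\phi(x)=\int(x-z)^{-1}d\mu_\phi(z),\qquad\int|\im z|^{-n}d|\mu_\phi|(z)<\infty .
\end{equation}

\section{Infrared scale and construction of $\cJ$}

We begin with the dispersion law. Let $\omega$ be the $2$-periodic function with $\omega(q)=q-q^2/2$ on $[0,2]$. It is an increasing concave function of $\operatorname{dist}(q,2\Z)$. Hence it is even, subadditive and $1$-Lipschitz, and
\begin{equation}\label{omega}
\tfrac12\operatorname{dist}(q,2\Z)\le\omega(q),\qquad\omega(k-1)\le\tfrac12|k^2-1|\qquad(q,k\in\R).
\end{equation}
The second bound is an equality for $|k|\le1$. For $|k|>1$ it follows from $\omega(k-1)\le|k|-1$.

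\begin{proposition}\label{prop-E}
The function $E$ is real analytic and has minimal period $2$. Moreover:
\begin{enumerate}
\item $E'(\cP(\theta))=\int_{-1}^1k\,w(k,\theta)\,dk\Big/\int_{-1}^1w(k,\theta)\,dk$.
\item There is $\eta\in(0,1)$ such that $|E(P+q)-E(P)|\le(1-\eta)\,\omega(q)$ for all $P,q\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\cP'>0$, $\cP(\theta+1)=\cP(\theta)+2$ and $\cE(\theta+1)=\cE(\theta)$. This gives analyticity, periodicity and (1). For $0<\theta<1$, $\delta$ is strictly decreasing in $k$, so $\cE(\theta)<\frac12=\cE(0)$. Thus the period is minimal.

Let $0<q<2$, $P=\cP(\theta)$ and $P+q=\cP(\theta')$. The function $\Delta:=\delta(\cdot,\theta')-\delta(\cdot,\theta)$ takes values in $(0,1)$ and has integral $q$ over $[-1,1]$. Therefore
\[
|E(P+q)-E(P)|=\Big|\int_{-1}^1k\,\Delta(k)\,dk\Big|<\int_{1-q}^1k\,dk=\omega(q).
\]
The ratio of the two sides extends continuously to $q=0$ and $q=2$, where it equals $|E'(P)|<1$. Compactness gives (2).
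\end{proof}

Next we describe the eigenvectors of $H(P)$. Let $\fh:=L^2(0,L)\oplus\mathbb C$ and $\xi:=(0,1)\in\fh$. For $\theta\notin\Z$ put $\Lambda=\Lambda(\theta):=-\frac g2\cot\pi\theta$, and define the resonant level (Friedrichs) Hamiltonian
\begin{equation}\label{h}
h_\theta(\phi,\nu):=\Big(-i\phi',\ \Lambda\nu+\tfrac{\sqrt g}2\big(\phi(0)+\phi(L)\big)\Big)
\end{equation}
on the pairs with $\phi\in H^1(0,L)$ and $\phi(L)-\phi(0)=i\sqrt g\,\nu$. It is self-adjoint with compact resolvent (see Section \ref{sec-lip}), and $1$-periodic in $\theta$. Its eigenvectors are $\big(e^{ikx},(e^{ikL}-1)/(i\sqrt g)\big)$, where
\begin{equation}\label{bethe}
k-\tfrac g2\cot\tfrac{kL}2=\Lambda .
\end{equation}
For each $n\in\Z$ there is exactly one solution $k_n$ in $\big(\frac{2n}N,\frac{2n+2}N\big)$, and it increases from one end of this interval to the other as $\Lambda$ runs through $\R$. For $0<\theta<1$, \eqref{bethe} reads
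\begin{equation}\label{kn}
k_n=\tfrac2N\big(n+\delta(k_n,\theta)\big).
\end{equation}
The normalized eigenvectors $\varphi_n$ satisfy
\begin{equation}\label{weight}
|\la\varphi_n,\xi\ra|^2=\frac{\ell(k_n)}{L+\ell(k_n)},\qquad
\ell(k):=\frac g{(k-\Lambda)^2+g^2/4}=\frac{g\,w(k,\theta)}{\Lambda^2+g^2/4}.
\end{equation}

Let $a(u)$, $u\in\fh$, be the annihilation operators on the fermionic Fock space over $\fh$. We regard $\bigwedge^NL^2(0,L)$ as a subspace of this space. We call $P$ \emph{generic} if $NP\notin\Z$. For generic $P$, a set $I\subset\Z$ with $N+1$ elements is \emph{admissible} if
\[
\sum_{n\in I}n<\tfrac12NP<\sum_{n\in I}(n+1).
\]
In this case there is a unique $\theta_I\in(0,1)$ for which $\sum_{n\in I}k_n=P$. We let $\Phi_I:=\bigwedge_{n\in I}\varphi_n$, evaluated at $\theta=\theta_I$.

\begin{proposition}\label{prop-bethe}
For generic $P$, the vectors $a(\xi)\Phi_I$, with $I$ admissible, form an orthogonal basis of $\bigwedge^NL^2(0,L)$. They are eigenvectors of $H(P)$ with eigenvalues $E_I=\frac12\sum_{n\in I}k_n^2$. For every $\psi\in\bigwedge^NL^2(0,L)$,
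\begin{equation}\label{vrep}
\la\psi,v(P)\,a(\xi)\Phi_I\ra=\big\la\psi,a\big(h_{\theta_I}\1_B(h_{\theta_I})\xi\big)\Phi_I\big\ra ,
\end{equation}
where $B$ is any bounded interval containing all $k_n$, $n\in I$.
\end{proposition}

These are McGuire's eigenfunctions \cite{Mc}; their determinantal form goes back to \cite{Ed,CZ}, see also \cite{GPZ}. We need completeness, so we give a full proof in Appendix \ref{app-bethe}.

The energy of the particles and holes in $\Phi_I$ is
\[
X_I:=\tfrac12\sum_{n\in I\triangle S}|k_n^2-1|,\qquad S:=\{n:|k_n|\le1\}.
\]

\begin{proposition}\label{prop-K}
There is a constant $C_0$ such that, for all $P\in\R$,
\begin{equation}\label{K}
K(P):=H(P)-\tfrac N6-E(P)+\tfrac{C_0}N\ \ge\ 0 .
\end{equation}
For generic $P$, the eigenvalues $K_I$ of $K(P)$ satisfy
\begin{equation}\label{KI}
\eta X_I\le K_I,\qquad\omega\big(P-\cP(\theta_I)\big)\le X_I+C/N .
\end{equation}
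Moreover, $E_N(P)=\frac N6+E(P)+O(1/N)$, uniformly for $P$ in bounded sets.
\end{proposition}

\begin{proof}
Let $I_0:=\{-\frac{N+1}2,\dots,\frac{N-1}2\}$ and $y_n:=(2n+1)/N$. By \eqref{kn}, $k_n=y_n+\frac2N(\delta(k_n,\theta)-\frac12)$. We have
\[
\sum_{I_0}y_n=0,\qquad\frac12\sum_{I_0}y_n^2=\frac{(N+1)(N+2)}{6N},
\]
and $\partial_k\delta$ is bounded. Comparing sums with integrals gives, uniformly in $\theta\in(0,1)$,
\[
\sum_{I_0}k_n=\cP(\theta)+O(1/N),\qquad\frac12\sum_{I_0}k_n^2=\frac N6+\cE(\theta)+O(1/N).
\]
The set $S$ is obtained from $I_0$ by deleting at most two indices, for which $1<|k_n|<1+1/N$. Since $|I|=|I_0|$, we conclude that
\begin{equation}\label{EI}
E_I=\tfrac N6+\cE(\theta_I)+X_I+O(1/N)
\end{equation}
and
\[
P-\cP(\theta_I)=\sum_{I\setminus I_0}(k_n-1)-\sum_{I_0\setminus I}(k_n-1)+O(1/N).
\]
Subadditivity of $\omega$ and \eqref{omega} yield the second bound in \eqref{KI}. By Proposition \ref{prop-E}(2),
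\[
|\cE(\theta_I)-E(P)|\le(1-\eta)X_I+C/N .
\]
Together with \eqref{EI}, this gives the first bound in \eqref{KI} if $C_0$ is large, and hence \eqref{K} for generic $P$.

One of the translates $I_0+m$ is admissible, with $|m|\le|P|+1$. For $P$ in a bounded set it has $X_I=O(1/N)$, so $E_I=\frac N6+E(P)+O(1/N)$. The statements for non-generic $P$ follow by continuity.
\end{proof}

The free gas has ground state energy $\frac N6-\frac1{6N}$, and $g>0$. Hence $\frac12v(P)^2\le K(P)+C$, so that $G(P):=v(P)-E'(P)$ obeys
\begin{equation}\label{Gbound}
\|G(P)(K(P)+1)^{-1/2}\|\le C .
\end{equation}

The regularity on which our argument rests is the following.

\begin{proposition}\label{prop-lip}
Let $\phi\in C_c^\infty(\R)$. The functions $\theta\mapsto\phi(h_\theta)$ and $\theta\mapsto(\Lambda(\theta)+i)\phi(h_\theta)\xi$ extend continuously from $\R\setminus\Z$ to $\R$. They are $C^1$ on $\R\setminus\Z$, and
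\[
\|\partial_\theta\phi(h_\theta)\|_{\rm tr}+\big\|\partial_\theta\big[(\Lambda(\theta)+i)\phi(h_\theta)\xi\big]\big\|\le C_\phi ,
\]
uniformly in $N$ and $\theta$.
\end{proposition}

The proof is given in Section \ref{sec-lip}. We can now prove the key estimate.

\begin{theorem}\label{key}
There are $\rho_*,C_1>0$ such that, for all odd $N$, all $P\in\R$ and $N^{-1}\le\rho\le\rho_*$,
\[
|\la\psi,G(P)\psi\ra|\le C_1\varpi(\rho)\|\psi\|^2,\qquad\psi\in\Ran\1(K(P)\le\rho).
\]
\end{theorem}

\begin{proof}
Assume first that $P$ is generic, and define $\theta_*$ by $\cP(\theta_*)=P$. Then $\theta_*\notin\Z$, since $\cP(\Z)\subset\Z$. We take $\rho_*\le\min(\eta,\frac14)$ and consider only the finitely many admissible $I$ with $K_I\le\rho$. For these, \eqref{KI} gives $X_I\le\rho/\eta\le1$, so $|k_n|<2$ for all $n\in I$. By \eqref{KI}, \eqref{omega} and $\inf\cP'>0$, we may shift each $\theta_I$ by an integer, which does not change $h_{\theta_I}$, so that
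\begin{equation}\label{close}
|\theta_I-\theta_*|\le C\rho .
\end{equation}

Fix a real $\zeta\in C_c^\infty((-3,3))$ with $\zeta=1$ on $[-2,2]$. Fix also a smooth $f$ with $f(k)=\frac12(k^2-1)$ for $|k|\le2$, $f\ge1$ for $|k|\ge2$, and $f=2$ for $|k|\ge3$. We set
\begin{align*}
A_j(\theta)&:=a\big((\Lambda(\theta)+i)\,h_\theta^j\,\zeta(h_\theta)\xi\big),\qquad j=0,1,\\
Q(\theta)&:=\dG(f(h_\theta))-\inf\operatorname{spec}\dG(f(h_\theta)),
\end{align*}
where the infimum refers to the whole Fock space. For fermions, $\|a(u)\|=\|u\|$ and $\|\dG(T)\|\le\|T\|_{\rm tr}$. By Proposition \ref{prop-lip}, the functions $A_0$, $A_1$ and $Q$ are therefore Lipschitz in norm, uniformly in $N$.

Let $\psi_I$ be the normalization of $a(\xi)\Phi_I$, and let $\chi_I$ be the multiple of $\Phi_I$ for which $A_0(\theta_I)\chi_I=\psi_I$. By \eqref{vrep} and the definition of $X_I$,
\begin{equation}\label{three}
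\la\psi,v(P)\psi_I\ra=\la\psi,A_1(\theta_I)\chi_I\ra,\qquad Q(\theta_I)\chi_I=X_I\chi_I .
\end{equation}
We define the dressing map on $\Ran\1(K(P)\le\rho)$ by
\[
\cJ\sum_Ic_I\psi_I:=\sum_Ic_I\chi_I,\qquad M:=\|\cJ\| .
\]
The number $M$ is finite, but we do not yet know that it is bounded in $N$.

Let $\psi=\sum c_I\psi_I$ be a unit vector and $\chi:=\cJ\psi$. We show below that, for $A\in\{A_0,A_1,Q\}$,
\begin{equation}\label{freeze}
\Big\|\sum_Ic_IA(\theta_I)\chi_I-A(\theta_*)\chi\Big\|\le C\rho M .
\end{equation}
Since $\sum c_IX_I\chi_I=\cJ\sum c_IX_I\psi_I$ has norm at most $M\rho/\eta$, it follows that
\begin{equation}\label{low}
\|\psi-A_0(\theta_*)\chi\|\le C\rho M,\qquad\|Q(\theta_*)\chi\|\le C\rho M .
\end{equation}

In Appendix \ref{app-free} we prove the following estimate for free fermions. There are numbers $n_0,n_1$ with $C^{-1}\le n_0\le C$ and $n_1=E'(P)\,n_0$ such that
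\begin{equation}\label{free}
\big|\la A_0(\theta_*)\phi,A_j(\theta_*)\phi\ra-n_j\|\phi\|^2\big|\le C\varpi(\rho)
\quad\text{if}\quad\|\phi\|\le1,\ \|Q(\theta_*)\phi\|\le\rho .
\end{equation}
We apply it to $\phi=\chi/(CM)$. With $j=0$ and $\psi$ chosen so that $\|\chi\|=M$, \eqref{low} gives
\[
n_0M^2\le(1+C\rho M)^2+C\varpi(\rho)M^2 .
\]
Hence $M\le C$ if $\rho_*$ is small enough.

Now let $\psi$ be an arbitrary unit vector in the range. The norms $\|A_j(\theta_*)\|$ are bounded, by \eqref{weight}. From \eqref{three}--\eqref{free} we obtain
\[
1=n_0\|\chi\|^2+O(\varpi(\rho)),\qquad\la\psi,v(P)\psi\ra=n_1\|\chi\|^2+O(\varpi(\rho)).
\]
Thus $\la\psi,v(P)\psi\ra=E'(P)+O(\varpi(\rho))$, as claimed.

If $P$ is not generic, let generic $P'$ tend to $P$ and put $\psi':=\1(K(P')\le2\rho)\psi$. Then $\psi'\to\psi$ by norm resolvent convergence, and $\la\psi',G(P')\psi'\ra\to\la\psi,G(P)\psi\ra$ by \eqref{Gbound}. It remains to halve $\rho_*$ and double $C_1$.
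\end{proof}

\begin{proof}[Proof of \eqref{freeze}]
Write $A(\theta_I)-A(\theta_*)=\int\sigma_I(s)A'(s)\,ds$, where $\sigma_I$ is the indicator function of the interval between $\theta_*$ and $\theta_I$, with the appropriate sign. By \eqref{close}, the vector in \eqref{freeze} equals
\[
\int_{|s-\theta_*|\le C\rho}A'(s)\,\cJ\Big(\sum_I\sigma_I(s)c_I\psi_I\Big)\,ds .
\]
The $\psi_I$ are orthonormal, so the argument of $\cJ$ has norm at most one. Since $\|A'(s)\|\le C$, the bound follows.
\end{proof}

\section{The limit $F\searrow0$}\label{sec-lim}

We pass to the slow time $\tau=Ft$ and write $K=K(P_0+\tau)$, $G=G(P_0+\tau)$. Primes on operators denote $\tau$-derivatives. After removing a phase from $\psi_t$, we have
\begin{equation}\label{slow}
iF\partial_\tau\psi=K\psi,\qquad K'=G,\qquad G'=1-E''(P_0+\tau).
\end{equation}
Expectations in $\psi$ are denoted by $\la\,\cdot\,\ra$. We define the moving threshold
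\[
\rho(\tau):=\exp\Big[-\big(\tfrac12|\log\e|^{1/2}-C_1\tau\big)^2\Big],\qquad
0\le\tau\le c\,|\log\e|^{1/2},
\]
with $c:=(\frac12-5^{-1/2})/C_1$. It satisfies
\begin{equation}\label{rho}
\e^{1/4}\le\rho\le\e^{1/5},\qquad\rho'=2C_1\varpi(\rho)\ge C_1\varpi(2\rho).
\end{equation}
If $\e_0$ is small, Theorem \ref{key} applies with $2\rho$ in place of $\rho$.

\begin{proposition}\label{prop-ad}
Under the conditions of Theorem \ref{main},
\[
\|\1(K>2\rho)\psi\|^2\le C(1+\tau)\,\e^{1/4}.
\]
\end{proposition}

\begin{proof}
Choose a real $\beta\in C_c^\infty((1,2))$ with $\int\beta^2=1$, and $u\in C_c^\infty(\R)$ with $u(x)=\int_x^\infty\beta^2$ for $x\ge0$. Let
\[
\widehat K:=K/\rho,\qquad B:=\widehat K'=\rho^{-1}\big(G-(\rho'/\rho)K\big),\qquad R=R(z):=(\widehat K-z)^{-1},
\]
and abbreviate $\beta(\widehat K)$ by $\beta$. On the range of $\beta$ we have $\rho\le K\le2\rho$. Theorem \ref{key} and \eqref{rho} give
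\begin{equation}\label{sign}
\beta B\beta\le\rho^{-1}\big(C_1\varpi(2\rho)-\rho'\big)\beta^2\le0 .
\end{equation}

By \eqref{HS}, $\partial_\tau u(\widehat K)=-\int RBR\,d\mu_u$ and $\int R^2d\mu_u=\beta^2$. We use the identities
\[
2RBR=R^2B+BR^2-[R,[R,B]],\qquad\beta^2B+B\beta^2=2\beta B\beta+[\beta,[\beta,B]],
\]
together with $[R,B]=-[\widehat K,Y]$, where $Y(z):=\rho^{-1}RGR$. They yield
\begin{equation}\label{decomp}
\partial_\tau u(\widehat K)=-\beta B\beta+[\widehat K,Z],\qquad
Z:=\frac12\int[\beta,Y]\,d\mu_\beta-\frac12\int[R,Y]\,d\mu_u .
\end{equation}
By \eqref{Gbound}, $\|GR\|\le C|\im z|^{-1}$ and $\|BR\|\le C\rho^{-1}|\im z|^{-1}$ for $z$ in a bounded set. Since $R'=-RBR$ and $G'$ is bounded, we obtain
\[
\|Z\|\le C\rho^{-1},\qquad\|Z'\|\le C\rho^{-2}.
\]

Equation \eqref{slow} implies $\la[\widehat K,Z]\ra=-i(F/\rho)\big(\partial_\tau\la Z\ra-\la Z'\ra\big)$. Integrating by parts and using $F\le\e$ and $\rho\ge\e^{1/4}$, we find
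\begin{equation}\label{osc}
\Big|\int_0^\tau\la[\widehat K,Z]\ra\,d\tau'\Big|\le C(1+\tau)F\e^{-3/4}\le C(1+\tau)\e^{1/4}.
\end{equation}
As $u(\widehat K)$ commutes with $K$, we have $\partial_\tau\la u(\widehat K)\ra=\la\partial_\tau u(\widehat K)\ra$. By \eqref{sign}--\eqref{osc}, $\la u(\widehat K)\ra$ can therefore decrease by at most $C(1+\tau)\e^{1/4}$.

At $\tau=0$, \eqref{init} and Proposition \ref{prop-K} give $\la K\ra\le C\e$, so $1-\la u(\widehat K)\ra\le\la K\ra/\rho\le C\e^{3/4}$. The claim follows from $\1(K>2\rho)\le1-u(\widehat K)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

By \eqref{slow} and \eqref{Gbound},
\begin{equation}\label{work}
\partial_\tau\la K\ra=\la G\ra,\qquad\|G\psi\|\le C(1+\la K\ra)^{1/2}.
\end{equation}
Hence $\|G\psi\|\le C(1+\tau)$. Let $\Pi:=\1(K\le2\rho)$ and $\Pi^\perp:=1-\Pi$. Then
\[
\la G\ra=\la\Pi\psi,G\Pi\psi\ra+\la\Pi^\perp\psi,G\psi\ra+\la G\Pi\psi,\Pi^\perp\psi\ra .
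\]
We estimate the first term by Theorem \ref{key}, and the other two by Proposition \ref{prop-ad} and $\|G\Pi\|\le C$. This gives
\[
|\la G\ra|\le C\e^{1/5}|\log\e|^{1/2}+C(1+\tau)^{3/2}\e^{1/8}.
\]
For $\tau\le c|\log\e|^{1/2}$, both this bound and its integral over $[0,\tau]$ are at most $C\e^{1/9}$. This proves \eqref{vel} and \eqref{pos}. By \eqref{work}, it also shows that $\la K\ra\le C\e^{1/9}$. Since $K\ge0$, the left side of \eqref{heat} is at most $\la K\ra$. \qed

\section{Lipschitz continuity of the dressing}\label{sec-lip}

In this section we prove Proposition \ref{prop-lip}.

\noindent\textit{Step 1.} We first compute the dependence of the resolvent on $\Lambda$. Integration by parts shows that $h_\theta$ is symmetric. For $z\notin\R$, put
\[
y(z):=\Big(\frac{i\sqrt g\,e^{izx}}{e^{izL}-1},\,1\Big),\qquad m(z):=z-\frac g2\cot\frac{zL}2 .
\]
Neither depends on $\theta$, and \eqref{h} gives
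\begin{equation}\label{y}
(h_\theta-z)\,y(z)=(\Lambda-m(z))\,\xi .
\end{equation}
Taking the scalar product with $y(z)$, we find $\im m(z)=\|y(z)\|^2\im z$. In particular, $|\im m(z)|\ge|\im z|$, so $\xi\in\Ran(h_\theta-z)$. The first component of the resolvent equation can always be solved with $\nu=0$ and $\phi$ periodic. Thus $h_\theta-z$ is onto, and $h_\theta$ is self-adjoint. Its resolvent $r_\Lambda(z)$ is compact, because the domain lies in $H^1(0,L)\oplus\mathbb C$.

The derivative of $h_\theta$ with respect to $\Lambda$ is $|\xi\ra\la\xi|$. By \eqref{y},
\begin{equation}\label{res}
r_\Lambda(z)\xi=\frac{y(z)}{\Lambda-m(z)},\qquad
r_\Lambda(z)-r_0(z)=\Big(\frac1{\Lambda-m(z)}+\frac1{m(z)}\Big)|y(z)\ra\la y(\bar z)| .
\end{equation}

\noindent\textit{Step 2.} We now derive bounds that are uniform in $L$ and $\Lambda$. Let $z$ vary in a bounded set and put $s:=|\im z|$. Since $|\cot(zL/2)|\le\coth(sL/2)$ and $L\ge\pi$,
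\[
|m(z)|\le Cs^{-1},\qquad\|y(z)\|\le Cs^{-1},\qquad
\Big|\frac{\Lambda+i}{\Lambda-m(z)}\Big|\le1+\frac{|m(z)+i|}s\le Cs^{-2}.
\]
Moreover, $|\partial_\theta\Lambda|\le C|\Lambda+i|^2$. Differentiating \eqref{res}, we obtain
\[
\|\partial_\theta r_\Lambda(z)\|_{\rm tr}+\big\|\partial_\theta\big[(\Lambda+i)r_\Lambda(z)\xi\big]\big\|\le Cs^{-6}.
\]
By \eqref{res}, both $r_\Lambda(z)$ and $(\Lambda+i)r_\Lambda(z)\xi$ have the same limit for $\Lambda\to+\infty$ as for $\Lambda\to-\infty$. They therefore extend continuously across $\theta\in\Z$. Integration against the measure $\mu_\phi$ of \eqref{HS} completes the proof. \qed

\appendix

\section{Proof of Estimate \eqref{free}}\label{app-free}

All quantities are evaluated at $\theta=\theta_*$. Let $u_0:=(\Lambda+i)\zeta(h_\theta)\xi$. By \eqref{weight},
\begin{equation}\label{u0}
|\la\varphi_n,u_0\ra|^2=\frac{b\,\zeta(k_n)^2w(k_n,\theta)}{L+\ell(k_n)},\qquad b:=\frac{g(1+\Lambda^2)}{\Lambda^2+g^2/4}\in[C^{-1},C].
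\end{equation}
Here $0<\ell\le4/g$. The functions $w$, $1/w$ and $\partial_kw$ are bounded for $|k|\le3$, uniformly in $\theta$.

Set $b_n:=a(\varphi_n)$ for $n\notin S$ and $b_n:=a^*(\varphi_n)$ for $n\in S$. Then
\[
Q=\sum_n|f(k_n)|\,b_n^*b_n,\qquad A_j=U_j+V_j^* .
\]
The operators $U_j$ and $V_j$ are linear combinations of the $b_n$ with $n\notin S$ and $n\in S$, respectively. Only indices with $|k_n|\le3$ occur, and by \eqref{u0} the coefficients are $O(N^{-1/2})$. Normal ordering gives
\begin{equation}\label{normal}
A_0^*A_j=\sum_{n\in S}k_n^j|\la\varphi_n,u_0\ra|^2+U_0^*U_j-V_j^*V_0+V_0U_j+(V_jU_0)^* .
\end{equation}
The sum equals $n_j+O(1/N)$, where
\[
n_j:=\frac b{2\pi}\int_{-1}^1k^jw(k,\theta)\,dk .
\]
We have $C^{-1}\le n_0\le C$, and $n_1=E'(P)n_0$ by Proposition \ref{prop-E}(1).

Let $U,V$ be any two of the operators $U_0,U_1,V_0,V_1$, and let $s\ge N^{-1}$. The operator $b_n$ vanishes on $\Ran\1(Q\le s)$ if $|f(k_n)|>s$, and it always leaves this space invariant. At most $CNs$ indices satisfy both $|k_n|\le3$ and $|f(k_n)|\le s$. Therefore
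\begin{equation}\label{soft}
\|U\,\1(Q\le s)\|\le Cs^{1/2},\qquad\|VU\,\1(Q\le s)\|\le Cs,\qquad\|U\|\le C .
\end{equation}

Let $J$ be the smallest integer with $2^J\rho\ge1$. We decompose $\phi=\sum_{l=0}^{J+1}\phi_l$ according to the spectrum of $Q$. The part $\phi_0$ corresponds to $Q\le\rho$, the parts $\phi_l$ with $1\le l\le J$ to $2^{l-1}\rho<Q\le2^l\rho$, and $\phi_{J+1}$ to $Q>2^J\rho$. For $l\ge1$ we have $2^{l-1}\rho\|\phi_l\|\le\|Q\phi_l\|$. By \eqref{soft} and $\sum_l\|Q\phi_l\|^2\le\rho^2$,
\begin{align*}
\|U\phi\|&\le C\rho^{1/2}+C\sum_{l\ge1}(2^l\rho)^{-1/2}\|Q\phi_l\|\le C\rho^{1/2},\\
\|VU\phi\|&\le C\rho+C\sum_{l\ge1}\|Q\phi_l\|\le C\rho\,(J+1)^{1/2}\le C\varpi(\rho).
\end{align*}
Inserting these bounds into \eqref{normal} proves \eqref{free}. \qed

\section{Proof of Proposition \ref{prop-bethe}}\label{app-bethe}

\noindent\textit{Step 1: Eigenvectors.} Put $c_n:=e^{ik_nL}-1$, which is not zero. Since $a(\xi)^2=0$, the vector $a(\xi)\Phi_I$ lies in $\bigwedge^NL^2(0,L)$. Up to a non-zero factor, it is the determinant $\Psi(x_1,\dots,x_N)$ with columns indexed by $n\in I$, first row $(c_n)$, and further rows $(e^{ik_nx_j})$, $j=1,\dots,N$.

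The difference $\Psi|_{x_j=L}-\Psi|_{x_j=0}$ is a determinant with two equal rows, so $\Psi$ belongs to the form domain. Expand $\Psi$ along the first row. Inside the cube $(0,L)^N$, the operator $v(P)$ multiplies the term containing $c_n$ by $k_n$, because $\sum_Ik_n=P$. This proves \eqref{vrep}. It also shows that the differential expression in \eqref{fiber} multiplies $\Psi$ by $E_I$ inside the cube.

Integrating by parts in the quadratic form, we see that $\Psi$ is an eigenvector provided that
\begin{equation}\label{bc}
\tfrac i2\big[(p_j-v(P))\Psi\big]_{x_j=0}^{x_j=L}+g\,\Psi|_{x_j=0}=0\qquad\text{for all }j .
\end{equation}
Expand $\Psi$ along the first row and the row of $x_j$. Each term is $c_ne^{ik_lx_j}-c_le^{ik_nx_j}$ times a minor independent of $x_j$. Its contribution to \eqref{bc} is this minor times
\[
i(k_l-k_n)c_nc_l+g(c_n-c_l).
\]
This vanishes, because \eqref{bethe} says that $k_n-ig/c_n=\Lambda+ig/2$ for all $n$.

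\noindent\textit{Step 2: Orthogonality.} We have $\dG(h_{\theta_I})\Phi_I=P\Phi_I$ for every admissible $I$, and the operators $\dG(h_\theta)$ differ from each other by multiples of $a^*(\xi)a(\xi)$. Hence
\[
\big(\Lambda(\theta_I)-\Lambda(\theta_{I'})\big)\la a(\xi)\Phi_{I'},a(\xi)\Phi_I\ra=0 .
\]
If $\theta_I=\theta_{I'}$ and $I\ne I'$, then $I\setminus I'$ has at least two elements, since both sets have total momentum $P$. The one-body operator $a^*(\xi)a(\xi)$ then has no matrix element between $\Phi_I$ and $\Phi_{I'}$. Finally, $\|a(\xi)\Phi_I\|^2=\sum_I|\la\varphi_n,\xi\ra|^2>0$.

\noindent\textit{Step 3: Completeness.} We fix $N$ and $P$ and vary $g$. The admissible sets do not depend on $g$, and $E_I(g)$ is real analytic for $g>0$ by the implicit function theorem.

As $g\searrow0$ with $\Lambda$ fixed, $k_n$ tends to the point of $[\frac{2n}N,\frac{2n+2}N]$ nearest to $\Lambda$. The sum of these limits over $I$ is continuous and non-decreasing in $\Lambda$, and it is locally constant only at values in $\frac2N\Z$. Since $P$ is generic, $\Lambda(\theta_I)$ converges to a point $\Lambda_0\in(\frac{2r}N,\frac{2r+2}N)$ for some $r\in I$. The momenta converge to $\Lambda_0$ and to the $N$ distinct numbers
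\[
\tfrac{2n+2}N\quad(n\in I,\ n<r),\qquad\tfrac{2n}N\quad(n\in I,\ n>r).
\]
These label a plane-wave eigenvector of $H(P)$ at $g=0$, with impurity momentum $\Lambda_0$. Conversely, any $N$ distinct points of $\frac2N\Z$ determine $\Lambda_0$ as $P$ minus their sum, hence $r$, and hence a unique admissible $I$. Thus the numbers $E_I(0+)$ list the spectrum at $g=0$ with multiplicity.

As a function of $g\in\R$, $H(P)$ is a self-adjoint holomorphic family of type (B) with compact resolvent. By Rellich's theorem \cite[Theorem VII.3.9 and Remark VII.4.22]{Ka2}, there are real analytic functions $\lambda_1(g),\lambda_2(g),\dots$ that list its eigenvalues with multiplicity for every $g$. Each $E_I$ agrees with some $\lambda_j$ on an uncountable set, hence for all $g>0$.

Outside a countable set of $g$, distinct functions in this list take distinct values. By Step 2, a given function therefore occurs among the $E_I$ at most as often as among the $\lambda_j$. At $g=0$ the two lists agree and all multiplicities are finite, so equality holds for every function. Consequently, for every $g>0$, the vectors $a(\xi)\Phi_I$ span each eigenspace of $H(P)$. \qed

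\end{document}
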